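\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title[The Dini threshold for stationary Navier--Stokes flows]{The Dini Threshold for Finite-Energy Stationary Solutions of the Three-Dimensional Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
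\subjclass[2020]{35Q30, 35A02, 35D30, 31A15}
\keywords{stationary Navier--Stokes equations, convex integration, critical spaces, Dini condition, logarithmic energy}

\begin{document}

\begin{abstract}
We determine how fast the local Reynolds number of a nonzero unforced stationary flow $u\in L^2(\R^3)$ can tend to zero at small scales. Given a concave modulus $\varpi$, there is such a flow with Reynolds number at most $\varpi(r)$ on every ball of radius $r$ if and only if
\[
\int_0^1\varpi(r)\,\frac{\dd r}{r}=\infty .
\]
The same condition decides whether $u$ can have a vector potential with modulus of continuity $\varpi$. When the integral diverges, the solutions can be taken compactly supported, and they satisfy an $h$-principle in a norm stronger than that of $BMO^{-1}$. In particular they can be small in $\dot B^{-1}_{\infty,q}$ for every $q>1$, while none exist for $q=1$. The building block is a Mikado flow whose cross-section is a derivative of the logarithmic potential of a Cantor measure.
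\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns square-integrable solutions of
\begin{equation}\label{eq:NS}
-\Delta u+\diver(u\otimes u)+\nabla p=0,\qquad \diver u=0\quad\text{in }\R^3 .
\end{equation}

\begin{definition}
A \emph{stationary weak solution} is a divergence-free field $u\in L^2(\R^3;\R^3)$ such that
\begin{equation}\label{eq:weak}
\int u\cdot\Delta\varphi\dd x+\int (u\otimes u):\nabla\varphi\dd x=0
\end{equation}
for all divergence-free $\varphi\in C_c^\infty(\R^3;\R^3)$.
\end{definition}

Zhao \cite{Zhao} recently showed that such a solution need not vanish. It can be compactly supported and small in $L^2$. Smallness in $L^2$ does not measure the strength of the nonlinearity, because that norm is not invariant under the scaling $u\mapsto\lambda u(\lambda\,\cdot)$. An invariant measure is the \emph{Reynolds number at scale $r$},
\[
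\Rey(u;r):=\sup_{x\in\R^3}\frac1{r^2}\int_{B(x,r)}|u|\dd y .
\]
Up to a constant, this is the radius times the mean speed. We ask how small it can be for a nonzero solution.

A \emph{modulus} is a continuous, concave, nondecreasing function $\varpi:[0,\infty)\to[0,\infty)$ that vanishes only at $0$. It is \emph{Dini} if $\int_0^1\varpi(r)r^{-1}\dd r<\infty$. Set
\[
[A]_\varpi=\sup_{x\ne y}\frac{|A(x)-A(y)|}{\varpi(|x-y|)},\qquad
\|u\|_{M^\varpi}=\sup_{r>0}\frac{\Rey(u;r)}{\varpi(r)} .
\]
A \emph{potential} of $u$ is an antisymmetric matrix field $A$ with $u=\diver A$. In three dimensions this is the same as a vector potential.

Our main result is the following dichotomy.

\begin{theorem}\label{thm:main}
Let $\varpi$ be a modulus.
\begin{enumerate}
\item[(i)] Suppose that $\varpi$ is not Dini. For every open ball $B\subset\R^3$ and every $\eps>0$, there is a distributional solution $(u,p)\in L^2\times L^1$ of \eqref{eq:NS} with $u\neq0$ and with a potential $A$, such that $u$, $p$ and $A$ have compact support in $B$ and
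\[
\|u\|_{L^2}+\|p\|_{L^1}+\|u\|_{M^\varpi}+\|A\|_{L^\infty}+[A]_\varpi<\eps .
\]
\item[(ii)] Suppose that $\varpi$ is Dini. If a stationary weak solution $u$ satisfies $\|u\|_{M^\varpi}<\infty$, or has a potential with $[A]_\varpi<\infty$, then $u=0$.
\end{enumerate}
\end{theorem}

For example, put $\ell=\log(1/r)$. As $r\to0$, a nonzero solution can satisfy $\Rey(u;r)\le\eps/(\ell\log\ell)$. It cannot satisfy $\Rey(u;r)\le C/(\ell(\log\ell)^{1+\delta})$ for any $C,\delta>0$.

\subsection{Further results}

Define
\[
\|A\|_*:=\|A\|_{L^\infty}+[A]_\varpi+\|\nabla A\|_{M^\varpi}.
\]

\begin{theorem}[An $h$-principle in a critical topology]\label{thm:h}
Let $\varpi$ be a modulus that is not Dini, let $B$ be an open ball, and let $A_0\in C_c^\infty(B)$ be antisymmetric. For every $\eps>0$ there is an antisymmetric $A$, compactly supported in $B$, such that $\|A-A_0\|_*<\eps$ and $\diver A$ is a nonzero stationary weak solution.
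\end{theorem}

\begin{corollary}[Critical spaces]\label{cor:besov}
Let $B$ be an open ball, and let $X$ be $BMO^{-1}(\R^3)$ or $\dot B^{-1}_{\infty,q}(\R^3)$ with $1<q\le\infty$. Every divergence-free field in $C_c^\infty(B;\R^3)$, including $0$, is a limit in $X$ of nonzero stationary weak solutions supported in $B$. The only stationary weak solution in $\dot B^{-1}_{\infty,1}(\R^3)$ is $0$.
\end{corollary}

The solutions are obtained by convex integration. De Lellis and Sz\'ekelyhidi brought this method into fluid mechanics \cite{DLS}, and Mikado flows are due to Daneri and Sz\'ekelyhidi \cite{DS}. Buckmaster and Vicol \cite{BV} used concentrated building blocks to treat viscosity. Luo \cite{Luo} found nonzero stationary $L^2$ solutions in dimensions $d\ge4$, and the three-dimensional case was settled in \cite{Zhao}. The strong density results of \cite{Zhao} hold in $L^p$ for $p<2$ and in $H^{-1}$, all of which are supercritical.

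In critical spaces, stationary examples were given by Lemari\'e-Rieusset \cite{LR}, Fujii \cite{Fujii}, and Cheskidov and Hou \cite{CH}. These are singular solutions. They are not required to be square integrable, and their product $u\otimes u$ is defined by a limiting procedure. The distinction matters. Cheskidov and Hou construct singular solutions on the torus in every Besov space of negative order, and they also prove that there is no nontrivial solution in $L^2\cap B^{-1}_{\infty,1}$. Part (ii) of Theorem \ref{thm:main} is a whole-space form of their uniqueness theorem, and we claim no novelty for it. Part (i) shows that on $\R^3$ its summability hypothesis cannot be relaxed to any non-Dini modulus.

We use the iteration scheme of \cite{Zhao}, together with the estimates from that paper listed in Section \ref{sec:prelim}. The new ingredient is the profile of Sections \ref{sec:measure} and \ref{sec:dipole}. The measure behind it is a variant of the Cantor constructions that relate Hausdorff gauges to logarithmic capacity; see \cite{Carleson}.

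The result falls short of the two principal Liouville problems for \eqref{eq:NS}. It does not decide whether a nonzero solution can lie in $L^{3,\infty}(\R^3)$, and it says nothing about smooth solutions that are bounded or have finite Dirichlet integral.

\section{Overview of the proof}

Consider a flow $\psi(y)k$, where $y\in\R^2$ is the variable transverse to the direction $k$. The scheme of \cite{Zhao} needs profiles with $\Delta\psi=\diver F$ for which $\|\psi\|_{L^2}$ is much larger than $\|F\|_{L^1}$. There, $\psi$ is a mollified point dipole. Its Reynolds number is the same at all scales between the core and the outer radius, so the smallest scale limits the amplitude at every other scale.

We spread the dipole over a probability measure $\mu$ and take
\[
\psi\approx\partial_1G*\mu,\qquad G(y)=\frac1{2\pi}\log|y| .
\]
Three quantities then decouple.
\begin{itemize}
\item The viscous flux is essentially $\mu e_1$, so its $L^1$ norm is bounded whatever $\mu$ is.
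\item The kinetic energy is the logarithmic energy of $\mu$, roughly $\int_0^1\mu(B_r)r^{-1}\dd r$.
\item The Reynolds number at scale $r$ is roughly $\mu(B_r)$.
\end{itemize}
If $\mu(B_r)\approx\varpi(r)$, the energy is infinite exactly when $\varpi$ is not Dini. After truncating at a small scale and normalizing in $L^2$, the flux and the $M^\varpi$ norm are both small.

Two points need care. First, mass outside $B_r$ also contributes to the Reynolds number at scale $r$, and for a general concave $\varpi$ this contribution is not $O(\varpi(r))$. We therefore use the gauge $\varpi(r)-\frac12\varpi(2r)$, for which it telescopes. Second, the obvious potential $e_1G*\mu$ is unbounded. We replace $e_1G$ by a kernel that is homogeneous of degree zero and has the same divergence.

Section \ref{sec:prelim} records the quoted tools. Sections \ref{sec:measure}--\ref{sec:mikado} construct the building blocks, and Sections \ref{sec:pert} and \ref{sec:iter} carry out the iteration. Section \ref{sec:rigid} proves rigidity and Corollary \ref{cor:besov}.

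\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Matrices carry the Frobenius norm, and $(\diver A)_i=\partial_jA_{ij}$. Functions on $\T^3=\R^3/\Z^3$ are identified with their periodic lifts. By concavity, a modulus satisfies
\begin{equation}\label{eq:concave}
\varpi(\lambda r)\le\lambda\varpi(r)\quad(\lambda\ge1),\qquad \varpi(r)\ge r\varpi(1)\quad(r\le1).
\end{equation}

Let $U$ be a ball. A \emph{Reynolds triple} in $U$ consists of $u,p,R\in C_c^\infty(U)$, with $R$ symmetric and trace-free, such that
\begin{equation}\label{eq:NSR}
-\Delta u+\diver(u\otimes u)+\nabla p=\diver R,\qquad\diver u=0 .
\end{equation}

\subsection{Quoted lemmas}
The first lemma is standard; see \cite[Lemmas 3.1 and 5.1]{Zhao}.

\begin{lemma}\label{lem:geom}
There are a finite set $\Lambda\subset\Z^3\setminus\{0\}$ and smooth functions $\Gamma_k$ such that
\[
M=\sum_{k\in\Lambda}\Gamma_k(M)^2\,k\otimes k
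\]
for every symmetric $M$ with $|M-I|<\frac12$. There are pairwise disjoint closed geodesics $\mathcal G_k\subset\T^3$, $k\in\Lambda$, with $\mathcal G_k$ parallel to $k$.
\end{lemma}

The second combines \cite[Lemmas 3.3, 7.1 and 8.1]{Zhao}. These are proved there for arbitrary smooth periodic profiles.

\begin{lemma}\label{lem:quoted}
Let $a\in C_c^\infty(U)$ and $\gamma\in\N$. In what follows, $C$ depends only on $U$, $a$ and the direction $k$.
\begin{enumerate}
\item[(a)] If $H$ is periodic and $s\in\{1,2\}$, then $\|H(\gamma\,\cdot)\|_{L^s(U)}\le C\|H\|_{L^s(\T^3)}$. Moreover,
\[
\Bigl|\int a^2|H(\gamma x)|^2\dd x-\|a\|_{L^2}^2\|H\|_{L^2(\T^3)}^2\Bigr|\le C\gamma^{-1}\|H\|_{L^2(\T^3)}^2 .
\]
\item[(b)] Let $W=\phi k$ be smooth and periodic, with $k\cdot\nabla\phi=0$. Let $S$ be smooth, periodic, symmetric and trace-free, with $\diver S=\Delta W$. Then there is a symmetric $E\in C_c^\infty(U)$ with
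\[
\diver E=\Delta\bigl(aW(\gamma x)\bigr),\qquad
\|E\|_{L^1}\le C\bigl(\gamma\|S\|_{L^1(\T^3)}+\|W\|_{L^1(\T^3)}\bigr).
\]
\item[(c)] Let $T$ be smooth, periodic and symmetric, with zero mean and zero divergence. Then there is a symmetric $O\in C_c^\infty(U)$ with
\[
\diver O=\diver\bigl(aT(\gamma x)\bigr),\qquad \|O\|_{L^1}\le C\gamma^{-1}\|T\|_{L^1(\T^3)} .
\]
\end{enumerate}
\end{lemma}

\section{Cantor measures of large logarithmic energy}\label{sec:measure}

From here until the end of Section \ref{sec:iter}, $\varpi$ is a fixed modulus that is not Dini. Constants may depend on $\varpi$, but never on the parameter $L$.

\begin{lemma}\label{lem:measure}
There are probability densities $\mu_L\in C_c^\infty((0,1)^2)$, $L\in\N$, invariant under $(y_1,y_2)\mapsto(y_2,y_1)$, such that
\begin{equation}\label{eq:theta}
\Theta_L(y,r):=\int\min\Bigl\{1,\frac r{|y-x|}\Bigr\}\mu_L(x)\dd x\le C\varpi(r)
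\qquad(y\in\R^2,\ r>0)
\end{equation}
and
\begin{equation}\label{eq:energy}
\mathcal I_L:=\iint\log\frac2{|y-x|}\,\mu_L(x)\mu_L(y)\dd x\dd y\longrightarrow\infty
\qquad\text{as }L\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: the gauge.}
Put
\[
b_j=\varpi(2^{-j})\quad(j\ge-1),\qquad c_j=b_j-\tfrac12b_{j-1}\quad(j\ge0).
\]
The function $\varpi(r)-\frac12\varpi(2r)$ vanishes at $0$, and its derivative $\varpi'(r)-\varpi'(2r)$ is nonnegative almost everywhere. Hence $(c_j)$ is nonnegative and nonincreasing. Telescoping gives
\begin{equation}\label{eq:telescope}
\sum_{j=0}^Jc_j\ge\frac12\sum_{j=0}^Jb_j-\frac12b_{-1},\qquad
\sum_{j=0}^J2^jc_j=2^Jb_J-\frac12b_{-1}.
\end{equation}
Since $\varpi$ is not Dini, $\sum b_j=\infty$, and therefore $\sum c_j=\infty$. In particular $c_0>0$. After multiplying $\varpi$ by a constant, we may assume $c_0=1$.

Define $m_0=1$ and
\[
m_j=\begin{cases}m_{j-1}/4&\text{if }m_{j-1}\ge4c_j,\\ m_{j-1}&\text{otherwise.}\end{cases}
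\]
Induction and the monotonicity of $(c_j)$ give $m_j\ge c_j$, so that
\begin{equation}\label{eq:msum}
\sum_jm_j=\infty .
\end{equation}
In both cases of the definition we have $m_j\le4c_j+\frac14m_{j-1}$. Multiplying by $2^j$, summing, and using \eqref{eq:telescope}, we obtain
\[
\sum_{j=0}^J2^jm_j\le4\cdot2^Jb_J+\frac12\sum_{j=0}^{J-1}2^jm_j .
\]
Hence
\begin{equation}\label{eq:mupper}
\sum_{j=0}^J2^jm_j\le8\cdot2^Jb_J .
\end{equation}

\medskip\noindent\textbf{Step 2: the measure.}
Let $\mathcal Q_0=\{[0,1)^2\}$. If $m_j=m_{j-1}/4$, let $\mathcal Q_j$ consist of all four dyadic children of each square in $\mathcal Q_{j-1}$. Otherwise keep only the lower left child of each square. Then $\mathcal Q_j$ consists of $1/m_j$ squares of side $2^{-j}$, and it is symmetric about the diagonal.

Fix a probability density in $C_c^\infty((0,1)^2)$ that is symmetric about the diagonal. Let $\mu_L$ be the sum of rescaled copies of it, one of mass $m_L$ in each square of $\mathcal Q_L$. For $j\le L$, every square in $\mathcal Q_j$ has mass $m_j$, and the other dyadic squares of that size have mass zero. Also $\mu_L\le C4^Lm_L$. Consequently
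\[
\mu_L\bigl(B(y,2^{-j})\bigr)\le Cm_j^L,\qquad
m_j^L:=\begin{cases}m_j&\text{if }0\le j\le L,\\ 4^{L-j}m_L&\text{if }j>L.\end{cases}
\]
We have $\sum_{j>L}2^jm_j^L=2^Lm_L$, and the sequence $2^Jb_J$ is nondecreasing by \eqref{eq:concave}. Thus \eqref{eq:mupper} gives
\[
\sum_{j=0}^J2^jm_j^L\le16\cdot2^Jb_J\qquad\text{for all }J\ge0 .
\]

\medskip\noindent\textbf{Step 3: the two estimates.}
For $r\ge1$, \eqref{eq:theta} follows from $\Theta_L\le1$. For $r<1$, choose $J\ge0$ with $2^{-J-1}<r\le2^{-J}$. Split the plane into $B(y,2^{-J})$, the dyadic annuli around $y$ up to radius $1$, and the exterior of $B(y,1)$. This gives
\[
\Theta_L(y,r)\le C2^{-J}\sum_{j=0}^J2^jm_j^L\le Cb_J\le C\varpi(r).
\]

For $x,y\in[0,1)^2$, let $N(x,y)$ be the number of $j\in\{1,\dots,L\}$ such that $x$ and $y$ lie in the same square of $\mathcal Q_j$. Then $|x-y|\le\sqrt2\,2^{-N(x,y)}$. The set of pairs that share a square of $\mathcal Q_j$ has $\mu_L\otimes\mu_L$ measure $m_j$. Therefore
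\[
\mathcal I_L\ge(\log2)\sum_{j=1}^Lm_j ,
\]
and \eqref{eq:energy} follows from \eqref{eq:msum}.
\end{proof}

\section{The Cantor dipole}\label{sec:dipole}

In this section $B_\rho$ denotes the disc of radius $\rho$ about the origin of $\R^2$.

\begin{lemma}\label{lem:dipole}
For all large $L$ there are $\psi_L\in C_c^\infty(B_3;\R)$, $F_L,Q_L\in C_c^\infty(B_3;\R^2)$, and numbers $\eps_L\to0$, such that
\begin{gather}
\|\psi_L\|_{L^2}=1,\qquad\psi_L=\diver Q_L,\qquad\Delta\psi_L=\diver F_L,\label{eq:d1}\\
\|F_L\|_{L^1}+\|Q_L\|_{L^\infty}+[Q_L]_\varpi\le C\eps_L,\label{eq:d2}\\
\int_{B(y,r)}|\nabla Q_L|\le C\eps_L\,r\varpi(r)\qquad(y\in\R^2,\ r>0).\label{eq:d3}
\end{gather}
In particular, $\|\psi_L\|_{L^1}+\|\nabla Q_L\|_{L^1}\le C\eps_L$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_L$ and $\Phi=G*\mu$, so that $\Delta\Phi=\mu$. Let
\[
K(y)=\frac{y_1\,y}{2\pi|y|^2},\qquad P=K*\mu .
\]
The kernel $K$ lies in $W^{1,1}_{\rm loc}$ and equals $y\,\partial_1G$. Since $\partial_1G$ is homogeneous of degree $-1$, Euler's identity gives $\diver K=\partial_1G$. Hence $\diver P=\partial_1\Phi$.

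Fix $\chi\in C_c^\infty(B_3)$ with $\chi=1$ on $B_2$, and define
\[
\widetilde Q=\chi P,\qquad
\widetilde\psi=\diver\widetilde Q,\qquad
\widetilde F=\nabla\widetilde\psi+(\partial_2,-\partial_1)(\chi\,\partial_2\Phi).
\]
These fields are smooth and supported in $B_3$, and $\diver\widetilde F=\Delta\widetilde\psi$. On $B_2$,
\[
\widetilde\psi=\partial_1\Phi,\qquad\widetilde F=(\Delta\Phi,0)=(\mu,0).
\]
The probability measure $\mu$ is supported in $B_{\sqrt2}$. Thus $\Phi$, $P$ and each of their derivatives are bounded on $B_3\setminus B_2$, uniformly in $L$. It follows that $\|\widetilde F\|_{L^1}\le C$.

Next, $|K|\le C$ and $|\nabla K(y)|\le C/|y|$. For $|y-y'|=r$ this gives
\[
|K(y-x)-K(y'-x)|+\frac1r\int_{B(y,r)}|\nabla K(z-x)|\dd z\le C\min\Bigl\{1,\frac r{|y-x|}\Bigr\}.
\]
Integrate against $\mu$ and apply \eqref{eq:theta}. The result is
\[
\|P\|_{L^\infty}+[P]_\varpi\le C,\qquad\int_{B(y,r)}|\nabla P|\le Cr\varpi(r).
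\]
By \eqref{eq:concave}, the same bounds hold for $\widetilde Q=\chi P$.

Finally, the symmetry of $\mu$ and Green's formula yield
\[
\|\widetilde\psi\|_{L^2}^2\ge\frac12\int_{B_2}|\nabla\Phi|^2
=-\frac12\int\Phi\,\mu+\frac12\int_{\partial B_2}\Phi\,\partial_r\Phi
\ge\frac{\mathcal I_L}{4\pi}-C .
\]
By \eqref{eq:energy}, $\eps_L:=\|\widetilde\psi\|_{L^2}^{-1}$ tends to zero. Set $(\psi_L,F_L,Q_L)=\eps_L(\widetilde\psi,\widetilde F,\widetilde Q)$.
\end{proof}

\section{Periodic Mikado profiles}\label{sec:mikado}

We place the profiles in tubes as in \cite[Section 5]{Zhao}. Choose $r_*\in(0,1)$ so small that the tubes of radius $4r_*$ around the geodesics $\mathcal G_k$ are embedded and pairwise disjoint. Let $\lambda_k$ be the length of $\mathcal G_k$, and let $y\in k^\perp\cong\R^2$ be the normal coordinate in its tube. In that tube put
\[
\phi_k=\frac{\psi_L(y/r_*)}{\lambda_k^{1/2}r_*},\qquad
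f_k=\frac{F_L(y/r_*)}{\lambda_k^{1/2}r_*^2},\qquad
q_k=\frac{Q_L(y/r_*)}{\lambda_k^{1/2}},
\]
with $f_k$ and $q_k$ regarded as vectors in $k^\perp$. Extend these fields by zero, and set
\begin{gather*}
W_k=\phi_kk,\qquad S_k=k\otimes f_k+f_k\otimes k,\\
\Omega_k=k\otimes q_k-q_k\otimes k,\qquad T_k=W_k\otimes W_k-k\otimes k .
\end{gather*}

\begin{proposition}\label{prop:mikado}
These fields are smooth and periodic, and the $W_k$ have pairwise disjoint supports. The tensor $S_k$ is symmetric and trace-free, $\Omega_k$ is antisymmetric, and
\begin{equation}\label{eq:m1}
\diver S_k=\Delta W_k,\qquad\diver\Omega_k=W_k,\qquad\diver T_k=0,\qquad\int_{\T^3}T_k=0 .
\end{equation}
Moreover, $\|W_k\|_{L^2(\T^3)}=|k|$, $\|T_k\|_{L^1(\T^3)}\le2|k|^2$, and
\begin{gather}
\|W_k\|_{L^1(\T^3)}+\|S_k\|_{L^1(\T^3)}+\|\nabla\Omega_k\|_{L^1(\T^3)}+\|\Omega_k\|_{L^\infty}+[\Omega_k]_\varpi\le C\eps_L,\label{eq:m2}\\
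\int_{B(x,r)}|\nabla\Omega_k|\le C\eps_L\,r^2\varpi(r)\qquad(x\in\R^3,\ 0<r\le r_*/2).\label{eq:m3}
\end{gather}
\end{proposition}

\begin{proof}
The fields $\phi_k,f_k,q_k$ are constant in the direction $k$. By \eqref{eq:d1},
\[
\diver f_k=\Delta\phi_k,\qquad\diver q_k=\phi_k,\qquad\int_{\T^3}\phi_k^2=1 .
\]
This gives \eqref{eq:m1} and the two bounds that follow it. The $L^1$ and $L^\infty$ bounds in \eqref{eq:m2} come directly from Lemma \ref{lem:dipole}.

A set of diameter at most $r_*$ that meets $\supp\Omega_k$ lies in a single lifted tube. There, \eqref{eq:d2} and \eqref{eq:concave} bound the increments of $\Omega_k$ over distances at most $r_*$. Larger increments are controlled by the $L^\infty$ bound. Likewise, \eqref{eq:m3} follows from \eqref{eq:d3} by integrating over a length $2r$ in the direction $k$.
\end{proof}

\section{The perturbation proposition}\label{sec:pert}

\begin{proposition}\label{prop:pert}
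Let $(u,p,R)$ be a Reynolds triple in $U$, and let $\delta>0$. There are an antisymmetric $D\in C_c^\infty(U)$ and a Reynolds triple $(\overline u,\overline p,\overline R)$ in $U$ with $\overline u=u+\diver D$, such that
\begin{align*}
\|D\|_*+\|\overline R\|_{L^1}&\le\delta,\\
\|\overline u-u\|_{L^2}&\le\bigl(12\|R\|_{L^1}\bigr)^{1/2}+\delta,\\
\|\overline p-p\|_{L^1}&\le4\|R\|_{L^1}+\delta .
\end{align*}
\end{proposition}

\begin{proof}
We use three parameters $\sigma>0$, $\gamma\in\N$ and $L$, chosen in this order. Constants $C$ may depend on the given triple and on $\sigma$. Constants $C_\gamma$ may also depend on $\gamma$.

\medskip\noindent\textbf{Step 1: amplitudes.}
Take $\theta\in C_c^\infty(U;[0,1])$ with $\theta=1$ on $\supp R$. Put
\[
s=4(\sigma^2+|R|^2)^{1/2},\qquad\rho=\theta^2s,\qquad a_k=\theta\,s^{1/2}\,\Gamma_k(I-R/s).
\]
Then $a_k\in C_c^\infty(U)$. Lemma \ref{lem:geom} and $\tr R=0$ give
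\begin{equation}\label{eq:amp}
\sum_ka_k^2\,k\otimes k=\rho I-R,\qquad\sum_k|k|^2a_k^2=3\rho,\qquad\|\rho\|_{L^1}\le4\|R\|_{L^1}+4\sigma|U| .
\end{equation}

\medskip\noindent\textbf{Step 2: the perturbation.}
Define
\[
D=\gamma^{-1}\sum_ka_k(x)\,\Omega_k(\gamma x),\qquad w=\diver D=v+z,
\]
where
\[
v=\sum_ka_kW_k(\gamma x),\qquad z=\gamma^{-1}\sum_k\Omega_k(\gamma x)\nabla a_k .
\]
The field $w$ is divergence-free because $D$ is antisymmetric. The $W_k$ have disjoint supports, so Lemma \ref{lem:quoted}(a), \eqref{eq:amp} and \eqref{eq:m2} yield
\begin{equation}\label{eq:vz}
\|v\|_{L^2}^2\le3\|\rho\|_{L^1}+C\gamma^{-1},\qquad
\|\nabla D\|_{L^1}+\|z\|_{L^2}+\|\nabla z\|_{L^1}\le C\eps_L .
\end{equation}

\medskip\noindent\textbf{Step 3: the critical norm.}
By \eqref{eq:concave}, $[\Omega_k(\gamma\,\cdot)]_\varpi\le\gamma[\Omega_k]_\varpi$ and $[a_k]_\varpi\le C$. Hence \eqref{eq:m2} gives
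\[
\|D\|_{L^\infty}+[D]_\varpi\le C\eps_L .
\]
Pointwise, $|\nabla D|\le C\eps_L+C\sum_k|\nabla\Omega_k|(\gamma x)$. For $r\le r_*/(2\gamma)$, \eqref{eq:m3} and \eqref{eq:concave} therefore imply
\[
\int_{B(x,r)}|\nabla D|\le C\eps_L\bigl(r^3+\gamma^{-1}r^2\varpi(\gamma r)\bigr)\le C\eps_L\,r^2\varpi(r).
\]
For larger $r$ we use the $L^1$ bound in \eqref{eq:vz}. Altogether,
\begin{equation}\label{eq:Dstar}
\|D\|_*\le C_\gamma\eps_L .
\end{equation}

\medskip\noindent\textbf{Step 4: the new stress.}
Apply Lemma \ref{lem:quoted}(b) to each term of $v$, and add the tensor $\nabla z+(\nabla z)^T-(\diver z)I$, whose divergence is $\Delta z$. This produces a symmetric $E\in C_c^\infty(U)$ with
\[
\diver E=\Delta w,\qquad\|E\|_{L^1}\le C\gamma\eps_L .
\]
By \eqref{eq:amp} and the disjointness of the supports,
\[
R+v\otimes v=\rho I+\sum_ka_k^2\,T_k(\gamma x).
\]
Lemma \ref{lem:quoted}(c), applied with $a_k^2$, gives a symmetric $O\in C_c^\infty(U)$ with
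\[
\diver(R+v\otimes v)=\nabla\rho+\diver O,\qquad\|O\|_{L^1}\le C\gamma^{-1}.
\]
Set
\[
M=O-E+u\otimes w+w\otimes u+v\otimes z+z\otimes v+z\otimes z
\]
and
\[
\overline u=u+w,\qquad\overline R=M-\tfrac13(\tr M)I,\qquad\overline p=p-\rho-\tfrac13\tr M .
\]
Substitution in \eqref{eq:NSR} shows that this is a Reynolds triple. Since $u$ is bounded, \eqref{eq:vz} gives
\begin{equation}\label{eq:M}
\|\overline R\|_{L^1}\le\|M\|_{L^1}\le C\bigl(\gamma^{-1}+\gamma\eps_L\bigr).
\end{equation}

Now choose $\sigma$ small, then $\gamma$ large, then $L$ large. The three conclusions follow from \eqref{eq:amp}--\eqref{eq:M}.
\end{proof}

\section{Iteration and proof of the existence results}\label{sec:iter}

Let $A_0\in C_c^\infty(B)$ be antisymmetric, and let $U\Subset B$ be a ball containing its support. Put
\[
u_0=\diver A_0,\qquad p_0=-\tfrac13|u_0|^2,\qquad R_0=u_0\otimes u_0+p_0I-\nabla u_0-(\nabla u_0)^T .
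\]
This is a Reynolds triple in $U$. Fix $\eta\in(0,1)$. For $n\ge0$, apply Proposition \ref{prop:pert} to $(u_n,p_n,R_n)$ with $\delta=\eta\,4^{-n}$. Call the resulting potential $D_n$ and the resulting triple $(u_{n+1},p_{n+1},R_{n+1})$.

The increments are summable. Hence $u_n\to u$ in $L^2$, $p_n\to p$ in $L^1$, and $R_n\to0$ in $L^1$. In particular $u_n\otimes u_n\to u\otimes u$ in $L^1$, so $(u,p)$ solves \eqref{eq:NS} in distributions. The series $A=A_0+\sum_nD_n$ converges in $\|\cdot\|_*$, and $u=\diver A$. The fields $u$, $p$ and $A$ vanish outside $U$, and
\begin{equation}\label{eq:final}
\begin{gathered}
\|A-A_0\|_*\le2\eta,\qquad\|p-p_0\|_{L^1}\le4\|R_0\|_{L^1}+C\eta,\\
\|u-u_0\|_{L^2}\le\bigl(12\|R_0\|_{L^1}\bigr)^{1/2}+C\eta^{1/2},
\end{gathered}
\end{equation}
with an absolute constant $C$. Moreover,
\begin{equation}\label{eq:nonzero}
\int u\cdot u_0=\|u_0\|_{L^2}^2-\int(A-A_0):\nabla u_0\ge\|u_0\|_{L^2}^2-2\eta\|\nabla u_0\|_{L^1}.
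\end{equation}
Thus $u\ne0$ whenever $u_0\neq0$ and $\eta$ is small enough.

\begin{proof}[Proof of Theorem \ref{thm:h}]
Smooth compactly supported fields have finite $\|\cdot\|_*$ norm, by \eqref{eq:concave}. After an arbitrarily small change of $A_0$ we may therefore assume $\diver A_0\neq0$. Now take $\eta$ small in \eqref{eq:final} and \eqref{eq:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Fix an antisymmetric $A_*\in C_c^\infty(B)$ with $\diver A_*\ne0$, and take $A_0=\tau A_*$. The quantities $\|A_0\|_*$, $\|u_0\|_{L^2}$, $\|p_0\|_{L^1}$ and $\|R_0\|_{L^1}$ all tend to zero with $\tau$. Also $\|u\|_{M^\varpi}\le C\|A\|_*$. Choose $\tau>0$ small, and then choose $\eta$ small in \eqref{eq:final} and \eqref{eq:nonzero}.
\end{proof}

\section{Rigidity and critical spaces}\label{sec:rigid}

Let $P_j$ be the Fourier multiplier with symbol $\zeta(2^{-j}\xi)$, where $\zeta$ is smooth and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $\Delta_j=P_j-P_{j-1}$ and
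\[
\beta_j(u)=2^{-j}\|P_ju\|_{L^\infty}.
\]
The kernel of $P_j$ is a rescaled Schwartz function. Covering $\R^3$ by balls of radius $2^{-j}$ gives
\begin{equation}\label{eq:beta1}
\beta_j(u)\le C\,\Rey(u;2^{-j})\le C\|u\|_{M^\varpi}\,\varpi(2^{-j}).
\end{equation}
The gradient of the kernel has mean zero. Hence, if $u=\diver A$, \eqref{eq:concave} also gives
\begin{equation}\label{eq:beta2}
\beta_j(u)\le C[A]_\varpi\,\varpi(2^{-j}).
\end{equation}

The next statement is the analogue on $\R^3$ of the uniqueness theorem in \cite{CH}. We include a proof so that the dichotomy is complete.

\begin{proposition}\label{prop:rigid}
If $u$ is a stationary weak solution and $\sum_{j\ge0}\beta_j(u)<\infty$, then $u=0$.
\end{proposition}

\begin{proof}
Write $\beta_j=\beta_j(u)$, $e_j=\|\Delta_ju\|_{L^2}^2$ and $E_J=\sum_{j\ge J}e_j$. By density, \eqref{eq:weak} holds for every divergence-free $\varphi\in H^3$. Taking $\varphi=\Delta_j^2u$ gives
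\[
4^je_j\le C\Bigl|\int(u\otimes u):\nabla\Delta_j^2u\Bigr| .
\]
Split $u=g+h$ with $g=P_{j-4}u$, so that $\|h\|_{L^2}^2\le CE_{j-3}$. The spectrum of $g\otimes g$ lies in $\{|\xi|\le2^{j-2}\}$, so this term does not contribute. By Bernstein's inequalities,
\begin{align*}
4^je_j&\le C\|h\|_{L^2}^2\|\nabla\Delta_j^2u\|_{L^\infty}+C\|g\|_{L^\infty}\|h\|_{L^2}\|\nabla\Delta_j^2u\|_{L^2}\\
&\le C4^j(\beta_j+\beta_{j-1}+\beta_{j-4})\,E_{j-3}.
\end{align*}
Dividing by $4^j$ and summing over $j\ge J$, we find
\[
E_J\le C\Bigl(\sum_{j\ge J-4}\beta_j\Bigr)E_{J-3}.
\]
Thus $E_J\le2^{-9}E_{J-3}$ for large $J$. Hence $E_J\le C8^{-J}$, and $u\in H^1\subset L^4$. We may now take $\varphi=u$ in \eqref{eq:weak}, after integrating the first term by parts. The cubic term vanishes, so $\nabla u=0$, and therefore $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
If $\varpi$ is Dini, then $\sum_{j\ge0}\varpi(2^{-j})<\infty$. Combine Proposition \ref{prop:rigid} with \eqref{eq:beta1} or \eqref{eq:beta2}.
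\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:besov}]
Let $\varpi(r)=1/\log(1/r)$ for $0<r\le e^{-2}$, and $\varpi(r)=\frac12$ for $r\ge e^{-2}$. This is a modulus, and it is not Dini. Suppose that $D$ is supported in $B$, and let $w=\diver D$.

The space $BMO^{-1}$ consists of the divergences of $BMO$ fields \cite{KT}, so $\|w\|_{BMO^{-1}}\le C\|D\|_{L^\infty}$. By \eqref{eq:beta2} for $j\ge1$, and by Bernstein's inequality for $j\le0$,
\[
2^{-j}\|\Delta_jw\|_{L^\infty}\le C_B\|D\|_*
\begin{cases}1/j&\text{if }j\ge1,\\ 8^j&\text{if }j\le0.\end{cases}
\]
Hence $\|w\|_X\le C\|D\|_*$ for each space $X$ in the statement. By the Poincar\'e lemma with compact supports, every divergence-free field in $C_c^\infty(B;\R^3)$ has a potential $A_0\in C_c^\infty(B)$. The first assertion now follows from Theorem \ref{thm:h}, with $D=A-A_0$.

For the second assertion, let $u\in L^2\cap\dot B^{-1}_{\infty,1}$. Then
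\[
\beta_j(u)\le\sum_{i\le j}2^{i-j}\bigl(2^{-i}\|\Delta_iu\|_{L^\infty}\bigr),
\]
which is summable in $j$. Proposition \ref{prop:rigid} applies.
\end{proof}

\end{document}
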